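# Ricci flow recovers uniquely from singularities modeled on κ-solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every dimension, that a Ricci flow through singularities is determined by its initial metric if its regions of high curvature are modeled on a compact class of κ-solutions. The initial metric may itself be singular, and we give a stability estimate. We use no symmetry and no classification of the models. This extends the uniqueness theorem of Bamler and Kleiner from necks to singularities modeled on $\mathbb R^{p+1}\times S^q$, such as the pinched discs through which $D^{p+1}\times S^q$ becomes $S^p\times D^{q+1}$. The main step shows that the models are determined by their asymptotics to a finite polynomial order.

### 0.1. Description of the problem

In this paper we prove that Ricci flow has at most one continuation through a large class of singularities, and that this continuation is stable.

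The example to keep in mind is the pinched disc of Carson [C1, C2]. A region $D^{p+1}\times S^q$, $q\ge2$, is expected to develop a singularity modeled on $\mathbb R^{p+1}\times S^q$. Carson constructs a flow out of the expected singular metric, in which the region becomes $S^p\times D^{q+1}$. Along the new $S^p$ it looks like the product of $\mathbb R^p$ with a Bryant soliton. The case $p=0$ is the recovery from a neckpinch in [ACK].

This flow is a subsequential limit of flows of symmetric mollifications. To regard it as *the* continuation, one must know that no other procedure leads to a different flow of the same kind. Some restriction is needed, since conical singularities can be resolved in several ways [AK]. We require regions of high curvature to resemble κ-solutions, as they always do in dimension three.

### 0.2. Earlier uniqueness results

Kleiner and Lott [KL] constructed three-dimensional flows through singularities, and Bamler and Kleiner [BK] proved that they are unique and stable. Haslhofer [Hs1] carried this proof over to higher-dimensional flows whose models have uniformly positive isotropic curvature. In both settings the only cylinder is $\mathbb R\times S^{n-1}$.

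Two ingredients of that proof are unavailable for $\mathbb R^{p+1}\times S^q$ with $p\geq1$. One is the Anderson–Chow estimate [AC] for the linearized flow, which is used in [Hs1] through the vanishing of the Weyl tensor. The other is an explicit description of the regions that emerge from a singularity: they are Bryant caps. For $p\ge1$ there are continuous families of models [La, Hs2, BL].

Haslhofer [Hs2] suggested that four-dimensional flow through cylindrical singularities should nevertheless be unique. His motivation was the theorem of Hershkovits and White [HW] that mean curvature flow is unique through singularities with mean convex neighborhoods. Theorem 3 is the Ricci flow counterpart of that theorem.

### 0.3. Precise statements

We normalize $|\mathrm{Rm}|$ so that $|R|\le|\mathrm{Rm}|$.

**Definition 1.** A *Ricci flow spacetime* over $[0,T]$ is an $(n+1)$-manifold $\mathcal M$ with a submersion $t:\mathcal M\to[0,T]$, a vector field $\partial_t$ with $\partial_tt=1$, and metrics $g_t$ on the slices $\mathcal M_t$ with $\mathcal L_{\partial_t}g=-2\mathrm{Rc}$. Its boundary is $\mathcal M_0\cup\mathcal M_T$. Integral curves of $\partial_t$ are *worldlines*. It is a *singular Ricci flow* if $\{R\le c\}$ is compact for every $c$. The slices, including $\mathcal M_0$, may be incomplete.

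A *κ-solution* is a connected, complete, nonflat Ricci flow $(N^n,g_t)_{t\le0}$ with bounded nonnegative curvature operator which is κ-noncollapsed at all scales.

**Definition 2.** A collection $\mathcal K$ of κ-solutions, with $n$ and κ fixed, is a *compact class* if:

- it is closed under parabolic rescaling and under replacing $g_t$ by $g_{t_0+t}$, $t_0\le0$;
- every sequence of pointed members with $R(y,0)=1$ subconverges to a member.

A point $x\in\mathcal M_t$ has a *$(\mathcal K,\epsilon)$-canonical neighborhood* if $R(x)>0$ and $(\mathcal M_t,R(x)g_t,x)$ is ε-close to such an $(N,g_0,y)$, in $C^{\lfloor1/\epsilon\rfloor}$ on the ball of radius $1/\epsilon$.

**Theorem 3.** *For every compact class $\mathcal K$ there is $\epsilon>0$ with the following property. Let $\mathcal M,\mathcal M'$ be singular Ricci flows over $[0,T]$ in which every point with sufficiently large $|\mathrm{Rm}|$ has a $(\mathcal K,\epsilon)$-canonical neighborhood. Then every isometry $\mathcal M_0\to\mathcal M_0'$ extends uniquely to a diffeomorphism $\mathcal M\to\mathcal M'$ preserving $t$, $\partial_t$ and $g$.*

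For smooth initial data the class need not be specified. Say that $\mathcal M$ is *modeled on κ-solutions* if, for some κ, every sequence of points with $|\mathrm{Rm}|\to\infty$ has a subsequence along which the slices, rescaled by the curvature at these points, converge smoothly to the final slice of a κ-solution.

**Corollary 4.** *A closed Riemannian manifold of any dimension is the initial slice of at most one singular Ricci flow over $[0,T]$ that is modeled on κ-solutions.*

On a spacetime put $\rho=\vartheta(R)$, where $\vartheta$ is smooth and nonincreasing, equals $1$ for $R\le1$, and equals $R^{-1/2}$ for $R\ge2$. We call a spacetime *controlled above scale $s$*, with constants $\epsilon$ and $B\geq1$, if $\{\rho\ge s\}$ is compact and at each of its points:

- if $|\mathrm{Rm}|\ge1$, there is a $(\mathcal K,\epsilon)$-canonical neighborhood;
- if $|\mathrm{Rm}|\le1$, then $|\nabla^m\mathrm{Rm}|\le B$ for $m\le10$.

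Nothing is assumed at smaller scales, so surgeries may take place there.

**Theorem 5.** *For every compact class there are $\epsilon,C$, and for every $B$ there is $s_0>0$, such that the following holds. Let $\mathcal M,\mathcal M'$ be spacetimes over $[0,1]$ controlled above a scale $s\le s_0$. Let $\phi_0:\mathcal M_0\cap\{\rho>s\}\to\mathcal M_0'$ be smooth and injective, with*
$$\rho^m|\nabla^m(\phi_0^*g'-g)|\le (s/\rho)^4,\qquad m\le2 .$$
*Then there is a time-preserving injective harmonic map heat flow $\phi:\{\rho>Cs\}\to\mathcal M'$, equal to $\phi_0$ at $t=0$, with $|\phi^*g'-g|\le(Cs/\rho)^4$.*

The proof rests on two results about ancient solutions. On a κ-solution we put $\rho=R^{-1/2}$, and we regard sets such as $\{\rho>a\}$ as subsets of spacetime. For a time-preserving map φ we write $h=\phi^*g'-g$.

**Definition 6.** An *$A$-asymptotic isometry* between κ-solutions $N,N'$ is a time-preserving diffeomorphism $\phi:U\to U'$ between open sets $U\supset\{\rho\ge A\}$ and $U'\supset\{\rho'\ge A\}$, such that $|h|\le\frac12$, $\frac12\le(\rho'\circ\phi)/\rho\le2$, and
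$$|h|+\rho|\nabla h|+\rho^2|\nabla^2h|+\rho|\partial_t\phi|\le A\rho^{-4}.$$

The inverse is again an asymptotic isometry, with a larger $A$.

**Theorem 7.** *Let φ be an $A$-asymptotic isometry between $N,N'\in\mathcal K$. Then there is a time-independent isometry $\Psi:N\to N'$ of the flows with $d(\phi,\Psi)\le C\rho^{-3}$ on $\{\rho\ge C\}$, where $C=C(\mathcal K,A)$.*

The exponent $4$ in Definition 6 cannot be replaced by $2$, as time translates of a shrinking cylinder show. For the model $\mathbb R^p\times\text{Bryant}$, a characterization among κ-solutions by asymptotics is proved in [BL].

Let $\nabla_t$ be the time derivative for which $\nabla_tg=0$, and let $\mathrm{Rm}(h)$ be the action of the curvature on symmetric tensors, with $\mathrm{Rm}(g)=\mathrm{Rc}$.

**Theorem 8.** *On any κ-solution, an ancient solution of $(\nabla_t-\Delta)h=2\mathrm{Rm}(h)$ with $|h|\le CR^2$ vanishes.*

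### 0.4. Examples and conjectured flows

The rescalings of $\mathbb R^{p+1}\times S^q$ and $\mathbb R^p\times\text{Bryant}$ form a compact class. These are the two models in the asymptotics of [C1]. By Theorem 3, a pinched disc on a compact space has at most one forward evolution with such neighborhoods, or with neighborhoods from any larger compact class. That evolution automatically keeps the symmetry of the initial metric.

Corollary 4 contains the uniqueness of the flows of [KL] on closed three-manifolds. It also applies to products of these flows with each other, or with smooth flows on closed manifolds. Their blow-ups are products of κ-solutions and Euclidean spaces, and they are not covered by [BK, Hs1].

We do not prove a general existence theorem. As in [BK, Hs1], canonical neighborhoods are a hypothesis, and we do not deduce them from an assumption on tangent flows. In dimension four, Haslhofer [Hs2] shows that his conjectured classification of ancient asymptotically cylindrical flows would make every blow-up near a cylindrical singularity a κ-solution. Corollary 4 supplies the remaining step from there to uniqueness.

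### 0.5. Description of the proof

Section 1 collects facts about κ-solutions. Section 2 proves Theorems 3 and 5, assuming Theorems 7 and 8. Those are proved in Sections 3 and 4, which do not depend on Section 2.

We follow [BK] in building a comparison map by harmonic map heat flow in short time steps, and in reducing a weighted estimate for it to a Liouville theorem. The difference is at the edge of the domain. There Theorem 7 produces a local almost-isometry, which is singled out by the past of the comparison map. We call it an anchor, and after each step we reset the map to the anchors. This extends the map over whatever has emerged from the singularity, without our having to know its shape.

Theorem 8 uses the barrier $ug+v(t)\mathrm{Rc}$, where $u$ solves the heat equation. Comparison with multiples of $\mathrm{Rc}$ goes back to Brendle [Br]. The term $ug$ handles directions in which $\mathrm{Rc}$ degenerates.

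Theorem 7 uses a nonlinear version of this barrier. Harmonic map heat flow into a nonnegatively curved target controls Lipschitz constants, as in Lee and Tam [LT]. If the target's clock is run slightly fast, a Lipschitz map turns into a distance nonincreasing map into a later slice of the target. We then slide the time shift down to zero, as one does with the avoidance principle in mean curvature flow.

## 1. κ-solutions

Constants $c,C$ depend only on $\mathcal K$ unless the context says otherwise. We write $\Box=\partial_t-\Delta$. Formulas (A1)–(A4) for harmonic map heat flow are in the appendix.

### 1.1. Known facts

**(F1)** On a κ-solution $R>0$ and $\partial_tR\ge0$ [Ha2]. On members of $\mathcal K$, compactness gives $|\nabla^m\mathrm{Rm}|\le C_m\rho^{-2-m}$, $|\nabla\rho|+|\partial_t\rho^2|\le C$ and $\operatorname{inj}\ge c\rho$.

**(F2)** Let ℓ be the reduced distance from a point $x$ at time $t$, on the slice $t-\tau$. Then $\min\ell\le n/2$ and $|\nabla\ell|^2+R\le C\ell/\tau$. This does not use noncollapsing. On a κ-solution, the rescalings by $\tau^{-1}$ at minima of ℓ subconverge as $\tau\to\infty$ to a nonflat shrinker, which has positive scalar curvature [P, §7, 11.2].

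**(F3)** The conjugate heat kernel measure $\nu=\nu_{x,\tau}$ on that slice satisfies $\nu\ge(4\pi\tau)^{-n/2}e^{-\ell}dV$ [P, 9.5] and $\nu(X)\nu(Y)\le e^{-d(X,Y)^2/8\tau}$ [HN]. The heat equation does not increase Lipschitz constants.

**(F4)** Complete Ricci flows of bounded curvature are unique forward [CZ] and backward [Ko] in time.

**(F5)** On a complete noncompact manifold with $\sec\ge0$, pointed limits at infinity split off a line. The supremum of the Busemann functions of the rays from a point has compact sublevel sets [CG]. If the manifold is simply connected with nonnegative curvature operator, it is the Riemannian product of its compact soul and a manifold diffeomorphic to a Euclidean space [No].

### 1.2. Regions of low curvature

Our spacetime paths consist of segments in slices and segments of worldlines. The *length* counts the former and the *duration* counts the latter.

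**Lemma 9.** *Let $N\in\mathcal K$.*

(a) *$\int R^m\,d\nu_{x,\tau}\le C_m(\rho(x)^2+\tau)^{-m}$ for $m>0$. The bound $C_m\tau^{-m}$ holds on every κ-solution.*

(b) *For $a\ge\rho(x)$ there is a path from $x$ into $\{\rho\ge a\}$, going backward in time, of length at most $Ca$ and duration at most $Ca^2$.*

(c) *Any $x_1,x_2$ are joined by a path in $\{\rho\ge ca\}$, where $a=\min\rho(x_i)$. If they lie in one slice at distance $d$, the path stays at earlier times and has length at most $C(a+d)$ and duration at most $C(a+d)^2$.*

(d) *$\pi_1(N)$ is finite.*

*Proof.* Call $p$ a τ-center of $x$ if $\ell(p)\le C_*$, for a large dimensional constant $C_*$. By (F2),
$$R\le C\tau^{-1}\big(1+d(p,\cdot)^2/\tau\big).\tag{1}$$
By noncollapsing and (F3), $\nu(B(p,\sqrt\tau))\ge c$, and hence $\nu\{d(p,\cdot)\ge \lambda\}\le Ce^{-\lambda^2/C\tau}$. This gives the bound $C_m\tau^{-m}$.

If $\tau\le\rho(x)^2$, the point $p$ on the worldline of $x$ is a center, by (F1). We have $R\le C\rho(x)^{-2}$ on $B(p,c\rho(x))$. Outside this ball (1) gives $R\le C\rho(x)^{-2}(1+d(p,\cdot)^2/\tau)^2$. This proves (a).

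Applying the heat flow to $d(p_1,\cdot)$ shows that τ-centers $p_i$ of points $x_i$ in one slice satisfy
$$d(p_1,p_2)\le d(x_1,x_2)+C\sqrt\tau.\tag{2}$$
Let $\tau_0\le\rho(x)^2$ and $\tau_j=2^j\tau_0$. Follow the worldline of $x$ back for time $\tau_0$, and then go along a geodesic to a minimum of ℓ. Follow that worldline back to $\tau_1$, where it is still a center, go to a minimum of ℓ, and repeat. By (1) and (2), the $j$th stage has length at most $C\sqrt{\tau_j}$ and lies in $\{\rho\ge c\sqrt{\tau_j}\}$. This proves (b).

For (c), move the later point backward to the slice of the other. Build both paths with $\tau_0=a^2$, and join them by a geodesic once $\tau_j\ge d^2$.

For (d), work on the universal cover. By (2), any finite set of translates of a center $p$ lies in $B(p,C\sqrt\tau)$ when τ is large. The balls of radius $c\sqrt\tau$ about them are disjoint, so volume comparison bounds their number. This is the argument of [Ba]. ∎

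**Lemma 10.** *Let $N\in\mathcal K$. For almost every $x$, $R(x,t)\to0$ as $t\to-\infty$. Consequently each set $\{\rho>a\}$ is connected. Moreover, two continuous time-independent maps $N\to N'$ to a κ-solution are equal if their distance tends to zero as $\rho\to\infty$.*

*Proof.* Let $Z$ be a bounded set on which $R\ge\delta$ at all times. Its volume at time $t$ is at least $e^{\delta|t|}\operatorname{vol}_0Z$. Since the curvature is bounded, its diameter grows at most linearly in $|t|$ [P, 8.3(b)]. Bishop's inequality gives $\operatorname{vol}_0Z=0$. With (F1) this proves the first claim.

Connectedness follows by going back along such a worldline and applying Lemma 9(c). The last claim holds because distances in $N'$ are nonincreasing in time. ∎

Call a κ-solution *eternal* if it extends to all real times as a κ-noncollapsed flow with uniformly bounded nonnegative curvature operator. A limit of a fixed $N\in\mathcal K$, at points with $R\ge c>0$ and $t\to-\infty$, is eternal.

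**Lemma 11.** *An eternal $N\in\mathcal K$ is contractible, and $\inf R=0$ on each slice.*

*Proof.* The second claim follows from (F2), with base point in the distant future. Split the universal cover by (F5). The flow splits by (F4). A compact simply connected factor of positive dimension would become singular in finite time, so the cover is contractible. By Lemma 9(d) the deck group is finite. It acts freely, so it is trivial. ∎

### 1.3. A maximum principle

**Lemma 12.** *There are $\epsilon_0,C$ with the following property. Let $N\in\mathcal K$ and $-\infty\le t_0<t_1\le0$. Let $f\ge0$ be bounded on $\{\rho\ge a,\ t_0\le t\le t_1\}$, and continuous except for downward jumps at a discrete set of times. Suppose that*
$$\Box f\le\epsilon_0\rho^{-2}f+M\rho^{-5}\ \text{ where }f>0,\qquad f\le M\rho^{-3}\ \text{ on }\{\rho=a\}.$$
*Suppose also that $f\le M\rho^{-3}$ at time $t_0>-\infty$, or that $t_0=-\infty$ and $\rho^3f$ is bounded. Then $f\le CM\rho^{-3}$.*

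*Proof.* Put $w(x)=\int_0^\infty\int R^{5/2}\,d\nu_{x,\tau}\,d\tau$, so that $\Box w=\rho^{-5}$. Lemma 9(a) gives $w\le C\rho^{-3}$. The range $\tau\le c\rho^2$ gives $w\ge c\rho^{-3}$.

For large $C'$ and small $\epsilon_0$, the function $z=(f-C'Mw)_+$, extended by zero, is a weak subsolution of $\Box z=\epsilon_0Rz$. If $t_0$ is finite, then $z=0$ by the maximum principle.

Otherwise let $b=\sup z/w<\infty$. In Duhamel's formula, the contribution of the initial time tends to zero as that time tends to $-\infty$, by Lemma 9(a). Therefore $z\le C\epsilon_0bw$, and $b=0$ if $\epsilon_0$ is small. ∎

We fix $\eta_1>0$ so small that the coefficient of $f$ in (A3) is at most $\epsilon_0\rho^{-2}$ whenever $\lambda\le\eta_1$, $f\le\eta_1\rho$, and the curvature scale of the target is within a factor $4$ of ρ.

### 1.4. Blow-ups

In a controlled spacetime, on $\{\rho\ge s\}$, we have
$$|\mathrm{Rm}|\le C\rho^{-2},\qquad|\nabla\rho|+\rho|\nabla^2\rho|+\rho|\partial_t\rho|\le C.\tag{3}$$
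The constant does not depend on $B$, since ρ is nonconstant only where there are canonical neighborhoods. Thus parabolic neighborhoods of size $c\rho(x)$ are relatively compact products when $\rho(x)\ge2s$.

**Lemma 13.** *Let $\mathcal M^i$ be controlled above scales $s_i$ with $\epsilon_i\to0$. Suppose that $\rho(x_i)\to0$ and $\rho(x_i)/s_i\to\infty$. Rescale so that $\rho(x_i)$ has a positive limit, and move $x_i$ to time $0$. Then a subsequence converges smoothly to the restriction of some $N\in\mathcal K$ to $[t_-,0]$, where $t_-\ge-\infty$ is the limit of the initial times. The convergence persists to any later time up to which $N$ continues as a κ-solution and the time intervals of the $\mathcal M^i$ extend.*

*Proof.* The slices through $x_i$ subconverge to the final slice of some $N\in\mathcal K$. Since $\partial_tR=\Delta R+2|\mathrm{Rc}|^2$ is determined by the slice, the canonical neighborhoods give
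$$-o(1)R^2\le\partial_tR\le CR^2.$$
So backward worldlines exist for any bounded time, or until the initial time, and they keep their canonical neighborhoods. We obtain a complete limit of bounded curvature, which is $N$ by (F4).

The upper bound on $\partial_tR$ extends the convergence forward by a time $c/\sup R$, and (F4) identifies the limit. This can be repeated. ∎

*Proof of Corollary 4 from Theorem 3.* Given two such flows, let $\mathcal K$ consist of all rescalings of the κ-solutions that occur as limits in either one. The normalized final slices form a compact set, by a diagonal argument. By (F1), Shi's estimates and (F4), convergence of final slices implies convergence of flows.

The proof of Lemma 13 uses only this compactness. It gives $t_-=-\infty$, because the initial curvature is bounded. Hence the earlier slices of a member are also limits, and $\mathcal K$ is a compact class. For every ε, both flows have $(\mathcal K,\epsilon)$-canonical neighborhoods at large curvature. ∎

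## 2. Uniqueness

In this section we prove Theorems 3 and 5, using Theorems 7 and 8. We consider data $\mathcal M,\mathcal M',\phi_0$ as in Theorem 5, together with a scale $r$. The data are *γ-fine* if $\epsilon\le\gamma$, $s\le\gamma r$ and $Br\le\gamma$.

### 2.1. Admissible maps

A map is *admissible* up to time $t'$ if it is a time-preserving injective harmonic map heat flow on $\{\rho>6r,\ t\le t'\}$, equals $\phi_0$ at $t=0$, and satisfies $|h|\le\eta_0$. The constant $\eta_0$ is fixed in the next lemma.

**Lemma 14.** *There are $\eta_0,\gamma_0,C_0$ such that, for $\gamma_0$-fine data, every admissible map satisfies $|h|\le C_0(r/\rho)^4$.*

*Proof.* We first show that on $\{\rho\ge7r\}$
$$|\mathrm{Rm}'|\circ\phi\le C\rho^{-2},\qquad\text{and hence}\qquad\Box|h|^2\le C\rho^{-2}|h|^2.\tag{4}$$
For $t\ge c\rho^2$ this follows from the interior estimates in (A2). At $t=0$ it follows from the assumption on $\phi_0$. For $t\le c\rho^2$, (A2) gives $|\partial_t\phi|\le C\eta_0t^{-1/2}$, so the bound persists by (3) in $\mathcal M'$.

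We claim that, for a suitable constant μ, the function $Q=e^{-\mu t}\rho^4|h|$ is at most $Cr^4$ on the compact set $\{\rho\ge7r,\ t\le t'\}$. This suffices, since $t\le1$.

Otherwise there are examples with $\eta_0,\gamma_0\le1/i$ and $\mu=i$, and maximum points $x_i$ with $Q(x_i)>ir^4$. These points have $t>0$ and $\rho(x_i)/r\to\infty$. At such a maximum, (3) and (4) give $\mu\le C\rho(x_i)^{-2}$. Hence $\rho(x_i)\to0$.

Apply Lemma 13 with $\rho(x_i)$ rescaled to $1$. The tensors $\tilde h_i=h_i/|h_i(x_i)|$ satisfy $|\tilde h_i|\le\rho^{-4}$ at earlier times, and $|\tilde h_i|\le i^{-1}\rho^{-4}$ on the initial slice.

If $t_->-\infty$, then (4) and the maximum principle on larger and larger balls give $|\tilde h_i(x_i)|\to0$, which is absurd. If $t_-=-\infty$, then by (A2) a subsequence converges to a nonzero solution of the linearized equation bounded by $R^2$. This contradicts Theorem 8. ∎

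Until the end of Section 2.3 we rescale so that $r=1$. The curvature and its first ten derivatives are then bounded on $\{\rho\ge\frac14\}$ in terms of $\mathcal K$.

**Lemma 15.** *There is $C_1\ge7$ with the following property. Take $\gamma_i$-fine data with $\gamma_i\to0$, maps admissible up to $t_i'$, and points $x_i$ at time $t_i'$ with $\rho(x_i)\ge\frac12$ bounded. Move $t_i'$ to $0$.*

*Along a subsequence, the two spacetimes converge on $[t_-,0]$ to $N,N'\in\mathcal K$, and the maps converge on $\{\rho>6\}$ to a map φ. There is an isometry $\Psi:N\to N'$ with*
$$d(\phi,\Psi)\le C_1\rho^{-3}\quad\text{on }\{\rho\ge C_1\}.\tag{5}$$
*If $t_->-\infty$, the initial maps converge to Ψ, and we extend φ to earlier times by Ψ.*

*Proof.* Lemma 13 gives $N$.

Suppose that $t_-=-\infty$. Choose $y\in N$, at a time $t_*\le0$, with $\rho(y)$ large. Base the targets at the images of points converging to $y$. Lemma 14 and (A2) show that their curvature scales are comparable to $\rho(y)$, so we get a limit $N'$ for $t\le t_*$. By Lemma 10 and (A2), the maps subconverge on the connected set $\{\rho>6,\ t\le t_*\}$ to an injective harmonic map heat flow φ with $|h|\le C_0\rho^{-4}$.

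By (A2), φ satisfies the estimates of Definition 6 on $\{\rho>a\}$, for some $a=a(\mathcal K)$. Its image contains $\{\rho'\ge A\}$ for a suitable $A=A(\mathcal K)$. Indeed, by Lemma 9(c) a given point of that set is joined to an image point by a path in $\{\rho'\ge cA\}$. This path lifts, since a lift has bounded speed and stays in $\{\rho>2a\}$.

Theorem 7 shows that $N'$ is isometric to $N$ for $t\le t_*$. By Lemma 13 the targets therefore converge up to time $0$. Repeating the argument on $t\le0$ gives (5).

Suppose now that $t_->-\infty$. Base the targets at the initial time, using $\phi_0$. The initial maps subconverge to an injective local isometry between complete slices, that is, to an isometry. By (F4) and Lemma 13 it is an isometry of flows, and the targets converge up to time $0$.

The admissible maps converge, since $|\partial_t\phi|\le C(t-t_-)^{-1/2}$ near the initial time. The extended limit is a weak harmonic map heat flow with bounded gradient, so it is smooth. Apply Theorem 7 as before. By Lemma 10, the isometry it gives is the limit of the initial maps. ∎

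### 2.2. Anchors

Fix $C_2\ge C_1+1$ with $C_1(C_2-1)^{-4}\le\eta_1$. Let φ be admissible up to $t'$, and let $x\in\mathcal M_{t'}$ with $\frac12\le\rho(x)\le C_2$. Let $P$ be the union of the backward worldlines through $\bar B(x,D)$, followed for time $\min(D,t')$.

A *$D$-anchor* at $x$ is a smooth map $\psi:P\to\mathcal M'$, preserving time and worldlines, such that:

1. $|\nabla^m(\psi^*g'-g)|\le1/D$ for $m\le4$;
2. $d(\psi,\phi)\le C_1\rho^{-3}+1/D$ on $P\cap\{\rho\ge C_1\}$;
3. $d(\psi,\phi_0)\le1/D$ on $P\cap\mathcal M_0$.

**Lemma 16.** *For each $D$ there is $\gamma(D)>0$ such that, for $\gamma(D)$-fine data, $D$-anchors exist for every such φ and $x$. In the setting of Lemma 15, if $D_i\to\infty$, then any $D_i$-anchors at points converging to a point of the limit spacetime converge to Ψ in $C^4_{loc}$.*

*Proof.* If the first claim failed along a sequence, we could apply Lemma 15 and transplant Ψ to the spacetimes of the sequence. For large $i$ this gives a $D$-anchor.

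For the second claim, condition 2 or 3 keeps the anchors at bounded distance from the base point. So they subconverge to a time-independent local isometry. If $t_-$ is finite, this is Ψ by condition 3. Otherwise it is Ψ by condition 2, (5) and Lemma 10. ∎

### 2.3. The comparison map

Choose η much smaller than $\eta_0$ and $\eta_1$. Then choose $\theta$ much smaller than η, and put $t_j=j\theta$. A smooth map $\bar\phi:\mathcal M_{t_j}\cap\{\rho>1\}\to\mathcal M'_{t_j}$ is *good* if it is injective and $|\nabla^mh|\le\eta$ for $m\le2$.

**Lemma 17.** *If θ is small, a good map is the initial value of an injective harmonic map heat flow on $\{\rho>2,\ t_j\le t\le t_{j+1}\}$. This flow has $|h|\le2\eta$, and moves points by at most $C\theta$ relative to the worldlines.*

*Proof.* The target has bounded curvature at the image of $\bar\phi$. By (3) we can extend $\bar\phi$ along worldlines for time θ, with bounded first and second derivatives. For $\phi=\exp_{\bar\phi}V$ the equation reads
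$$\nabla_tV=\Delta V+\mathcal B(V,\nabla V),$$
where $\mathcal B$ is uniformly bounded and Lipschitz for small $V$ and $\nabla V$.

Multiply $\mathcal B$ by a cutoff that is supported where $\rho(\cdot,t_j)\ge\frac54$ and equals $1$ where $\rho(\cdot,t_j)\ge\frac43$. Work on a smooth compact domain in $\{\rho(\cdot,t_j)>1\}$ containing $\{\rho(\cdot,t_j)\ge\frac98\}$, with zero initial and boundary values.

For the linear equation with source $b$, the maximum principle gives $|V|\le\theta\sup|b|$. Interior estimates at scale $\sqrt\theta$ give $|\nabla V|\le C\sqrt\theta\sup|b|$ on the support of the cutoff. Neither constant depends on the domain. The contraction principle therefore gives a solution with $|V|\le C\theta$ and $|\nabla V|\le C\sqrt\theta$.

The maps $\exp_{\bar\phi}(\lambda V)$, $0\le\lambda\le1$, are local diffeomorphisms. Two distinct preimages of a point for $\lambda=1$ can be continued to $\lambda=0$. They move by at most $C\theta$ and stay distinct. This contradicts the injectivity of $\bar\phi$. ∎

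*Proof of Theorem 5.* Take $D$ large and $\gamma\le\gamma(D)$ small. In the original units choose $r\in[s/\gamma,2s/\gamma]$ so that $1/(\theta r^2)$ is an integer. For small $s$ the data are γ-fine. By Lemma 14, it suffices to construct an admissible map up to the final time.

*The construction.* Start with $\bar\phi_0=\phi_0$. Suppose that good maps $\bar\phi_0,\dots,\bar\phi_j$ have been defined, with evolutions $\phi^0,\dots,\phi^j$ from Lemma 17, and that $\bar\phi_{l+1}=\phi^l(\cdot,t_{l+1})$ on $\{\rho\ge6\}$. The evolutions fit together to an admissible map up to $t_{j+1}$. Choose a $D$-anchor $\psi_x$ at every point of $\mathcal M_{t_{j+1}}$ with $\frac12\le\rho\le C_2$.

Cover $\{\frac12\le\rho\le7\}$ in this slice by small balls with centers $x_\alpha$ in that set and with bounded multiplicity. Take a subordinate partition of unity $\chi_\alpha$ with bounded derivatives. Let $\chi=\chi(\rho)$ be a fixed cutoff, equal to $0$ for $\rho\le5$ and to $1$ for $\rho\ge6$.

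For $\rho(y)\ge\frac12$, let $\bar\phi_{j+1}(y)$ be the center of mass of the point $\phi^j(y)$, with weight χ, and the points $\psi_{x_\alpha}(y)$, with weights $(1-\chi)\chi_\alpha$. We say that the step *succeeds* if:

- the points being averaged lie in a ball of a fixed small radius, so that the center of mass is defined;
- $\bar\phi_{j+1}$ is good on $\{\rho>1\}$;
- $d(\bar\phi_{j+1}(x),\psi_x(x))\le\eta$ whenever $1<\rho(x)\le C_2$.

We claim that every step succeeds if $D$ is large and γ is small. Otherwise take counterexamples with $D_i\to\infty$ and $\gamma_i\to0$, and consider in each the first step that fails.

*The pointwise conditions.* Suppose that a condition other than injectivity fails at $x_i$. Lemma 14 and (A2) give $|\nabla^mh|\le C(\theta)\rho^{-4}$ at the end of the step, where $\rho\ge7$. So $\rho(x_i)$ is bounded, and we may pass to the limit of Lemma 15.

By Lemma 16 all anchors converge to Ψ. The earlier steps succeeded, so the maps $\phi^l$ subconverge on $\{\rho>2\}$. Call the limit φ. It is a harmonic map heat flow on each step. Put $f=d(\phi,\Psi)$.

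At the start of a step, $f$ is multiplied by $\chi\le1$. Thus it jumps only downward, and vanishes afterwards on $\{\rho\le5\}$. At that moment $f\le\eta$ on $\{\rho<C_2\}$. During a step $f$ increases by at most $C\theta$. Together with (5) and the choice of $C_2$, this gives $f\le\eta_1\rho$ everywhere. By (A3),
$$\Box f\le\epsilon_0\rho^{-2}f .$$

Near a point with $\rho=3$, the function $f$ vanishes at the start of the step on a ball of definite radius, and it stays bounded there. The usual exponential barrier gives $f\le Ce^{-c/\theta}$ at that point. By (5), $\rho^3f$ is bounded. Lemma 12 now gives
$$f\le Ce^{-c/\theta}\rho^{-3}\quad\text{on }\{\rho\ge3\}.$$
Apply (A4) at scale $\sqrt\theta$ within the last step. At time $0$, on $\{\rho\ge4\}$, the map φ is within $C\theta^{-3/2}e^{-c/\theta}$ of Ψ in $C^3$.

For small θ it follows that the new centers of mass are defined near $x_i$. They converge in $C^3$ to $\exp_\Psi(\chi\exp_\Psi^{-1}\phi)$, whose $C^3$ distance from Ψ is much smaller than η. So the pointwise conditions hold at $x_i$ for large $i$, a contradiction.

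*Injectivity.* Suppose that distinct points $x_i,y_i$ have the same image under the new map. They cannot both lie in $\{\rho\ge6\}$. Their scalar curvatures differ by at most $C\eta$, so both have $\rho\le7$. Their distance cannot stay bounded along a subsequence, since the new maps converge in $C^1$ to a map that is $C^1$-close to the isometry Ψ.

So their distance tends to infinity, and we take limits at $x_i$ and at $y_i$ separately. The common image point identifies the two target limits with one $N'$. If $t_-=-\infty$, choose $z'\in N'$ with $\rho'(z')$ large. Otherwise choose $z'$ in the initial slice.

Both limiting maps have $z'$ in their image. By the inverse function theorem, points converging to $z'$ have preimages, under the admissible maps or under $\phi_0$, in bounded parabolic neighborhoods of both $x_i$ and $y_i$. These neighborhoods are disjoint for large $i$. This contradicts the injectivity of those maps. ∎

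### 2.4. Convergence

*Proof of Theorem 3.* Rescale so that $T$ is an integer and every point with $|\mathrm{Rm}|\ge1$ has a canonical neighborhood. Since singular initial slices are allowed, we may assume that $T=1$. For a suitable $B$, both flows are controlled above every scale.

Apply Theorem 5 to the given isometry and let $s\to0$. By (4), a compact set is mapped into a fixed compact set. On compact sets $h\to0$, and $|\partial_t\phi|\le o(1)t^{-1/2}$ by (A2). A subsequence therefore converges to a map $\Phi:\mathcal M\to\mathcal M'$ that preserves time and worldlines and is a local isometry on each slice. In the same way the inverse isometry extends to $\Phi':\mathcal M'\to\mathcal M$.

Such a map is determined on a connected component by its 1-jet at one point. Every component meets the initial slice. Indeed, $R+t$ attains a minimum on the component. This minimum cannot occur at a positive time, because there we would have
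$$0\ge\partial_t(R+t)=\Delta R+2|\mathrm{Rc}|^2+1\ge1.$$
Hence $\Phi'\Phi$ and $\Phi\Phi'$ are the identity, and the extension is unique. ∎

## 3. The linearized equation

In this section $N$ is any κ-solution. We consider smooth symmetric tensors $k$ which satisfy, for some $a>0$ and $C$,
$$k\ge0,\qquad(\nabla_t-\Delta)k\ge0,\qquad k\ge a\,\mathrm{Rc}-CR^2g.\tag{6}$$
The Ricci tensor itself is an example.

### 3.1. Null directions

**Lemma 18.** *Every null vector of $k$ is tangent to a static Euclidean factor of the universal cover of the flow.*

*Proof.* Pass to the universal cover. The sum of the lowest $m$ eigenvalues of $k$ is a supersolution of the heat equation. By the strong maximum principle, the nullity at a point is at most the nullity at any point of an earlier slice. So the nullity is constant for $t\le t_1$, for some $t_1$.

As in [Ha1, §8], the null space is then invariant under $\nabla$ and $\nabla_t$. To see this, put $S=(\nabla_t-\Delta)k$. For a null section $v$ we have $0\le S(v,v)=-2k(\nabla v,\nabla v)$. So $\nabla v$ is null and $Sv=0$, which gives $(\nabla_tk)v=0$. Thus the flow splits for $t\le t_1$ as $N_1\times N_2$, where $TN_1$ is the null space. By (6), $R_1\le CR^2$.

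The factor $N_1$ is noncollapsed. Suppose that $|\mathrm{Rm}_1|\le\varrho^{-2}$ on a ball $B_t(x,\varrho)\subset N_1$. By the Harnack inequality, the curvature on this set is at most $C\varrho^{-2}$ at all earlier times. By (F2), at time $t-\varrho^2$ there is a ball of radius ϱ in $N_2$ with the same bound. Noncollapsing of the product gives $B_{t-\varrho^2}(x,\varrho)$ volume at least $c\varrho^{\dim N_1}$. This ball lies in $B_t(x,\varrho)$, and its volume changes by a bounded factor up to time $t$.

Suppose that $N_1$ is not flat. Applying (F2) to both factors gives points at times $t_1-\tau_j\to-\infty$ with $R_1\ge c/\tau_j$ and $R\le C/\tau_j$. This contradicts $R_1\le CR^2$. So $N_1$ is Euclidean, and by (F4) the splitting holds at all times.

Let Π be the metric of the factor $N_2$, a parallel tensor. At time $t_1$ we have $k\ge\varphi\Pi$ for a positive function φ. Evolve φ by the Dirichlet heat equation on large domains. The maximum principle preserves this inequality, and φ stays positive. Hence later null vectors are also tangent to $N_1$. ∎

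**Lemma 19.** *Suppose that $k$ satisfies (6) and has bounded derivatives of all orders. For every $\beta>0$ and all sufficiently small $\delta>0$,*
$$\delta\,\mathrm{Rc}-k\le\beta\delta R^{3/2}g .$$

*Proof.* Otherwise there are unit vectors $e_i$ with $\mathrm{Rc}(e_i,e_i)>\beta R^{3/2}+i\,k(e_i,e_i)$. By the last inequality in (6), $R$ is bounded below at their base points. A pointed limit is a κ-solution carrying a tensor that satisfies (6), and a null vector of this tensor on which $\mathrm{Rc}$ is positive. This contradicts Lemma 18. ∎

### 3.2. The Liouville theorem

Let $u$ be the bounded solution of the heat equation with $u=R^{3/2}$ at time $t_0$. By Lemma 9(a) and the curvature bound,
$$u\le\omega(t-t_0),\qquad\omega(\tau):=C_N(1+\tau)^{-3/2},\qquad\int_0^\infty\omega=2C_N,\tag{7}$$
where $C_N$ does not depend on $t_0$. If $N\in\mathcal K$, we also have $u\le C\rho^{-3}$.

*Proof of Theorem 8.* Put $\mathcal P=\nabla_t-\Delta-2\mathrm{Rm}$. Since $\sec\ge0$, the operator $\mathrm{Rm}$ preserves nonnegative tensors. So $\mathcal P$ obeys the tensor maximum principle for bounded solutions. We have $\mathcal P\mathrm{Rc}=0$, and for $v(t)=2\int_0^{t-t_0}\omega$,
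$$\mathcal P(ug+v\,\mathrm{Rc})=(v'-2u)\mathrm{Rc}\ge0 .$$
Letting $t_0\to-\infty$, we find for every bounded ancient solution $\tilde h$ and every $b>0$ that
$$\tilde h\le bR^{3/2}g\quad\Longrightarrow\quad\tilde h\le4C_Nb\,\mathrm{Rc}.\tag{8}$$

In particular there is a least $a\ge0$ with $h\le a\,\mathrm{Rc}$. Suppose that $a>0$. Then $k=a\,\mathrm{Rc}-h$ satisfies (6). For small δ, Lemma 19 gives
$$h-(a-\delta)\mathrm{Rc}\le\beta\delta R^{3/2}g.$$
By (8), $h\le(a-\delta+4C_N\beta\delta)\mathrm{Rc}$. For small β this contradicts the choice of $a$. Hence $h\le0$, and the same applies to $-h$. ∎

## 4. Barriers

In this section we prove Theorem 7. We consider harmonic map heat flows $F_t:(N,g_t)\to(N',\hat g_t)$, where $N,N'\in\mathcal K$ and $\hat g_t=g'_{t+\sigma(t)}$. We write Λ for the largest eigenvalue of $F^*\hat g$ with respect to $g$.

### 4.1. Speeding up the target

**Lemma 20.** *Let $F_{t_0}:(N,g_{t_0})\to(N',g'_{t_0+\sigma_0})$ be smooth, with bounded first and second derivatives and $\Lambda\le1+bR^{3/2}$, where $b>0$. Put*
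$$\sigma(t)=\sigma_0+2b\int_0^{t-t_0}\omega.$$
*Then the harmonic map heat flow exists as long as $t\le0$ and $t+\sigma(t)\le0$, and it satisfies $\Lambda\le1+bu$.*

*Proof.* As long as $\Lambda\le1+\sigma'$, (A1) gives $(\nabla_t-\Delta)F^*\hat g\le0$. The maximum principle and (7) then give $\Lambda\le1+bu\le1+\sigma'/2$. So the condition persists. The gradient stays bounded, and the flow continues by (A4). ∎

### 4.2. Rigidity

**Lemma 21.** *Let $F:N\to N'$ and $G:N'\to N$ be ancient 1-Lipschitz harmonic map heat flows, with no time shift. Suppose that for some $C$, on $\{\rho\ge C\}$,*
$$d(GF,\mathrm{id})\le C\rho^{-3},\qquad|F^*g'-g|\le C\rho^{-4}.$$
*Then $F$ is a time-independent isometry.*

*Proof.* Put $H=GF$. Both flows have bounded geometry, so $F$ and $G$ have bounded derivatives in space and time. By Lemma 9(b), $d(H,\mathrm{id})$ is bounded. Hence both inequalities hold everywhere, with a larger $C$.

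They pass to pointed limits at points where $R$ is bounded below. In such a limit $N'$ could become flat. In Step 1 we therefore ask only that $N'$ be a complete connected ancient flow of bounded geometry and of the same dimension.

*Step 1: if $N$ is eternal, then $H=\mathrm{id}$ and $F$ is an isometry.* Otherwise choose a counterexample $N=\mathbb R^l\times N_0$ with $l$ as large as possible. By Lemma 11 and Lemma 18 for $k=\mathrm{Rc}$, the maximal Euclidean factor is the same at all times. By Lemma 11, $N_0$ is noncompact.

Fix a time. For $y=(\lambda e,p)$, with $e\in\mathbb R^l$ a unit vector,
$$d(Hx,y)\le d(x,y)+CR(p)^{3/2}.$$
Let $\lambda\to\pm\infty$, and then let $R(p)\to0$. This shows that $H$ preserves the Euclidean coordinates. Since it is 1-Lipschitz, $H=\mathrm{id}\times H_0$.

The displacement of $H_0$ tends to zero at infinity. If it did not, $R$ would be bounded below along a divergent sequence of points with definite displacement. By (F5), the limit would be a counterexample with a larger Euclidean factor. It follows that $H_0$ is properly homotopic to a map that is the identity outside a compact set. So it has degree one modulo two, and it is onto.

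Let $b_\gamma(x)=\lim_{\lambda\to\infty}(\lambda-d(x,\gamma(\lambda)))$ for a ray γ in $N_0$. Because $H_0$ is 1-Lipschitz and its displacement tends to zero, $b_\gamma\circ H_0\ge b_\gamma$. Let $K$ be one of the compact sublevel sets in (F5). Then $H_0^{-1}(K)\subset K$.

Choose a map $S:K\to K$ with $H_0S=\mathrm{id}$. It does not decrease distances. A map of a compact metric space to itself with this property is a surjective isometry [BBI, §1.6]. Thus $H_0$ is isometric on every such $K$.

So each $H_t$ is an isometry. Then $F_t$ preserves distances, and it is onto because its image is open and closed. Hence $F_t$ and $G_t$ are isometries. Their tension fields vanish, so they are independent of time. By Lemma 10, $H=\mathrm{id}$, a contradiction.

*Step 2: the general case.* Put $h=F^*g'-g$. Both $|h|$ and $d(H,\mathrm{id})$ tend to zero uniformly as $t\to-\infty$. Otherwise we could pass to an eternal limit that contradicts Step 1.

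Suppose that $m_i=\sup_{t\le-i}\rho^4|h|$ is positive for all $i$. Choose $x_i$ in this time range with $\rho^4|h|\ge m_i/2$, and rescale so that $\rho(x_i)=1$. By (A2), $h/|h(x_i)|$ subconverges to a nonzero solution of the linearized equation bounded by $2R^2$. This contradicts Theorem 8.

So for very negative times $F$ is a time-independent Riemannian covering. It is injective because $d(H,\mathrm{id})\to0$. By (F4) and uniqueness for the harmonic map heat flow, it remains the same isometry at all times. ∎

### 4.3. Confinement

From now on φ is an $A$-asymptotic isometry, and $f=d_{\hat g}(F,\phi)$.

**Lemma 22.** *Let $F$ be a harmonic map heat flow on $[t_0,t_1]$ with $0\le\sigma\le L$, $\sigma'\ge0$ and $\Lambda\le1+L\rho^{-3}$. Assume one of the following:*

- *$t_0>-\infty$, and $f\le L\rho^{-3}$ on $\{\rho\ge L\}$ at time $t_0$;*
- *$t_0=-\infty$, and $\rho^3f$ is bounded on some set $\{\rho\ge a\}$.*

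*Then $f\le C\rho^{-3}$ on $\{\rho\ge C\}$, where $C=C(\mathcal K,A,L)$. In the second case, also $|F^*\hat g-\phi^*\hat g|\le C\rho^{-4}$ there.*

*Proof.* Constants may depend on $A$ and $L$. We first check that, for large ρ,
$$|\partial_t\phi-\Delta_{g,\hat g}\phi|\le C\rho^{-5}.\tag{9}$$
With target metric $g'_t$ this follows from Definition 6. The difference of the connections of $\hat g_t$ and $g_t'$ is $\sigma\,\partial_t\Gamma'+O(\rho^{-5})$, where $\partial_t\Gamma'=O(\rho^{-3})$. The $g'$-trace of $\partial_t\Gamma'$ vanishes by the contracted Bianchi identity. Tracing with $\phi_*g^{-1}$ instead costs $O(\rho^{-3}|h|)$. This proves (9).

By (9) and (A3), there is $a_0\ge1+L$ such that
$$\Box f\le\epsilon_0\rho^{-2}f+C\rho^{-5}\qquad\text{where }\rho\ge a_0\text{ and }0<f\le\eta_1\rho .$$
Let $a\ge a_0$ be least such that $f\le\eta_1\rho$ on $\{\rho>a\}$. It is finite. In the second case this is clear. In the first case $F$ and φ move a bounded distance in a bounded time, so $f$ is bounded on $\{\rho\geq a_0\}$. Lemma 12 gives
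$$f\le Ca^4\rho^{-3}\quad\text{on }\{\rho\ge2a\}.\tag{10}$$
It remains to bound $a$. The last assertion of the lemma then follows from (9) and (A4).

Suppose that $a_i\to\infty$ along a sequence of examples. Choose $x_i$ with $a_i/2\le\rho(x_i)\le a_i$ and $f(x_i)>\eta_1\rho(x_i)$. Rescale by $a_i$, and move $x_i$ to time $0$. The flows, based at $x_i$ and $\phi_i(x_i)$, subconverge to members of $\mathcal K$, and the time shifts tend to zero. The maps $\phi_i$ converge to a time-independent injective local isometry $\bar\phi$ defined everywhere, hence to an isometry.

The maps $F_i$ stay at bounded distance from $\phi_i$ at some point. This follows from (10), or from the initial condition if the rescaled initial times stay bounded. By (A4) they subconverge locally uniformly to a 1-Lipschitz harmonic map heat flow $\bar F$. If its initial time is finite, its initial value is $\bar\phi$, and we extend it by $\bar\phi$ to earlier times.

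By (10), $d(\bar F,\bar\phi)\le C\rho^{-3}$ on $\{\rho>2\}$. By (A4), $|\bar F^*g'-g|\le C\rho^{-4}$ for large ρ. Lemma 21 with $G=\bar\phi^{-1}$ shows that $\bar F$ is a time-independent isometry, and Lemma 10 gives $\bar F=\bar\phi$. This contradicts the choice of $x_i$. ∎

### 4.4. Extension over the high curvature region

**Lemma 23.** *There are $b$ and $L$, depending on $N,N'$ and $A$, such that for all sufficiently negative $t$ there is a smooth map $(N,g_t)\to(N',g'_t)$ with the following properties. It equals φ on $\{\rho\ge L\}$, has bounded second derivatives, and satisfies $\Lambda\le1+bR^{3/2}$.*

*Proof.* Fix $a\geq A+1$ so large that the paths in Lemma 9(c) between points of $\{\rho\ge a\}$ stay in $\{\rho\ge A\}$. Limits as $t\to-\infty$ at points of bounded ρ are eternal. So Lemma 11 gives the following two statements for sufficiently negative $t$.

(i) Every point of $N$ with $\rho\le a$ is within a fixed distance $D$ of a point with $\rho=a$ in the same slice.

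(ii) For each $L_1$ and $m\ge2$ there is $L_2$ such that every $L_1$-Lipschitz map from the boundary of the standard $m$-simplex to $(N',g_t')$, whose image meets $\{\rho'\le2a+2\}$, has an $L_2$-Lipschitz extension to the simplex.

To see (ii), pass to a limit of counterexamples. The limiting map has a Lipschitz extension, since the limit manifold is contractible. Transplant this extension back and correct it along short geodesics.

Take a maximal λ-separated set of points $v$ in $(N,g_t)$, with λ small and fixed. Let $X$ be the nerve of the balls $B(v,2\lambda)$. Its dimension is bounded, and a partition of unity gives a uniformly Lipschitz map $\pi:N\to X$.

Put $v^*=v$ if $\rho(v)\ge a$. Otherwise let $v^*$ be a point given by (i). Define $J:X\to N'$ on vertices by $J(v)=\phi(v^*)$. On simplices whose vertices all have $\rho\ge a$, extend $J$ by centers of mass.

For any other simplex, the points $v^*$ satisfy $a\le\rho\le a+1$ and have mutual distances at most $2D+1$. Their images have bounded mutual distances, by Lemma 9(c) and Definition 6. Map the remaining edges to geodesics, and extend over the remaining simplices by (ii), in order of dimension.

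The map $J\pi$ is uniformly Lipschitz, and it is within $C\lambda$ of φ on $\{\rho\ge a+1\}$. Interpolate to φ along short geodesics on $\{a+1\le\rho\le a+2\}$, and mollify on $\{\rho<a+3\}$. The bound on Λ follows, because $R$ is bounded below on that set and $|h|\le AR^2$ elsewhere. ∎

### 4.5. Sliding

For a constant $\sigma\ge0$, a *σ-contraction* is a 1-Lipschitz harmonic map heat flow $(N,g_t)\to(N',g'_{t+\sigma})$, $t\le-\sigma$, for which $\rho^3f$ is bounded on some set $\{\rho\ge a\}$. Lemmas 20 and 22 give the following.

> $(*)$ Suppose that, for a sequence $t_0\to-\infty$, there are initial maps as in Lemma 20 with fixed $\sigma_0\geq0$ and $b$, and with $f\le L\rho^{-3}$ on $\{\rho\ge L\}$ for a fixed $L$. Then there is a $(\sigma_0+4C_Nb)$-contraction.

Indeed, the flows satisfy $\Lambda\le1+Cb\rho^{-3}$, so Lemma 22 confines them uniformly. They therefore subconverge as $t_0\to-\infty$. In this limit $u\to0$ and $\sigma(t)\to\sigma_0+4C_Nb$.

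*Proof of Theorem 7.* By Lemma 23 and $(*)$, a σ-contraction exists for some σ. By Lemma 22 and compactness there is a least such σ. Let $F$ be a corresponding contraction, and suppose that $\sigma>0$.

Put $k=g_t-F^*g'_{t+\sigma}\ge0$. By (A1), $(\nabla_t-\Delta)k\ge0$. By Lemma 22 and Definition 6, for large ρ,
$$k=g_t-\phi^*g'_{t+\sigma}+O(\rho^{-4})=2\sigma\,\mathrm{Rc}+O(R^2).$$
Hence $k$ satisfies (6), with a larger constant to cover the region where $R$ is bounded below. Its derivatives are bounded by (A4).

Given $\beta>0$, Lemma 19 gives $2\delta\,\mathrm{Rc}-k\le2\beta\delta R^{3/2}g$ for small δ. Also $g_t-g_{t+\delta}=2\delta\,\mathrm{Rc}+O(\delta^2R^2)$, and $R$ is bounded. So for small $\delta<\sigma$,
$$F_t^*g'_{t+\sigma}=g_t-k\le\big(1+3\beta\delta R^{3/2}\big)\,g_{t+\delta}.$$
Regard $F_t$ as an initial map at time $t_0=t+\delta$, with $\sigma_0=\sigma-\delta$ and $b=3\beta\delta$. It is still within $C\rho^{-3}$ of φ for large ρ. By $(*)$ there is a $(\sigma-\delta+12C_N\beta\delta)$-contraction. For small β this contradicts the choice of σ.

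Thus there is a $0$-contraction $F:N\to N'$. Applying the same argument to $\phi^{-1}$ gives a $0$-contraction $G:N'\to N$. For large ρ,
$$d(GFx,x)\le d(Fx,\phi x)+d(G\phi x,x)\le C\rho^{-3},$$
and $|F^*g'-g|\le C\rho^{-4}$ by Lemma 22. By Lemma 21, $\Psi=F$ is a time-independent isometry. Lemma 22 with $L=1$ gives the estimate, with a constant depending only on $\mathcal K$ and $A$. ∎

## Appendix A. Harmonic map heat flow

Let $g_t$ and $g_t'$ be Ricci flows, and let $\hat g_t=g'_{t+\sigma(t)}$ with $\sigma'\ge0$. Let $F$ solve $\partial_tF=\Delta_{g,\hat g}F$. Put $\hat K(X,Y)=\langle\hat R(X,Y)Y,X\rangle$, and let $e_i$ be a $g$-orthonormal frame.

**(A1) The Bochner formula.** The Ricci curvature of the domain cancels against the evolution of $g$, leaving
$$\big((\nabla_t-\Delta)F^*\hat g\big)(e,e)=-2|\nabla_edF|^2+2\sum_i\hat K(F_*e,F_*e_i)-2(1+\sigma')\widehat{\mathrm{Rc}}(F_*e,F_*e).$$
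If the target has $\sec\ge0$, then $\hat K(F_*e,\cdot)$ is a nonnegative quadratic form. The sum is then at most $\Lambda\widehat{\mathrm{Rc}}(F_*e,F_*e)$, and so
$$(\nabla_t-\Delta)F^*\hat g\le2(\Lambda-1-\sigma')F^*\widehat{\mathrm{Rc}} .$$

**(A2) Almost isometries.** Let $\sigma=0$, and suppose that $h=F^*g'-g$ is small. Then $\nabla dF$ is the difference of the connections of $g+h$ and $g$, so $|\partial_tF|\le C|\nabla h|$.

The curvature terms in (A1) are a contraction of $F^*\mathrm{Rm}'$ with $g^{-1}-(g+h)^{-1}$. Absorbing the gradient terms gives
$$\Box|h|^2\le C(|\mathrm{Rm}'|\circ F)|h|^2.$$
Writing $F^*\mathrm{Rm}'$ as the curvature of $g+h$ gives instead
$$(\nabla_t-\Delta)h=2\mathrm{Rm}(h)+h*\nabla^2h+\nabla h*\nabla h+\mathrm{Rm}*h*h,$$
with coefficients depending smoothly on $h$.

On a parabolic ball of radius ϱ where $|\mathrm{Rm}|\le\varrho^{-2}$, it follows that $\varrho^m|\nabla^mh|\le C_m\sup|h|$ on the half ball. Indeed, at unit scale, interpolation bounds the $C^\alpha$ norm of the nonlinear terms by $C\|h\|_{C^0}\|h\|_{C^{2,\alpha}}$. They are therefore absorbed in the interior Schauder estimate. No injectivity radius bound is needed, since one can pull back by the exponential map.

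**(A3) The distance between two maps.** Suppose that the target has $\sec\ge0$, and that $G$ satisfies $|\partial_tG-\Delta_{g,\hat g}G|\le E$. Suppose that $F$ and $G$ both have $\Lambda\le1+\lambda$, with $0\le\lambda\le1$. Let $f=d_{\hat g}(F,G)$. Assume that $0<f\le c\varrho$, where the target has curvature at most $C\varrho^{-2}$ and injectivity radius larger than $c\varrho$ near $G(x)$. Then
$$\Box f\le C\big(\lambda+f^2/\varrho^2\big)\varrho^{-2}f+E .$$

To see this, let γ be the geodesic from $F(x)$ to $G(x)$. Let $J_e$ be the Jacobi field along γ with end values $F_*e$ and $G_*e$. The first and second variation formulas give
$$\Box f\le\int_\gamma\Big(\sum_i\hat K(J_{e_i},\dot\gamma)-(1+\sigma')\widehat{\mathrm{Rc}}(\dot\gamma,\dot\gamma)\Big)+E .$$
Jacobi fields differ from linear interpolation by a relative error $O(f^2/\varrho^2)$. Hence $|J_e|^2\le(1+\lambda)(1+Cf^2/\varrho^2)|e|^2$. The sum is estimated as in (A1).

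**(A4) Regularity.** Where the geometries and $dF$ are bounded, the equation is a semilinear parabolic system. Solutions are uniformly Hölder continuous in time with exponent $\frac12$, and satisfy interior estimates of all orders.

Between complete flows of bounded geometry, smooth initial data with bounded first and second derivatives have a short-time solution, with $dF$ uniformly continuous in time. It is obtained as in Lemma 17, without the cutoff. The solution is unique among those with bounded gradient, and it continues as long as $dF$ stays bounded.

Finally, for $F$ and $G$ as in (A3), the difference $W=F-G$ in normal coordinates at scale $c\varrho$ satisfies
$$|\Box W|\le C(\varrho^{-2}|W|+\varrho^{-1}|\nabla W|+E).$$
If the domain also has bounded geometry at that scale, then in the interior
$$|\nabla W|\le C(\varrho^{-1}\sup|W|+\varrho\sup E).$$
If $E=0$, then $\varrho^m|\nabla^mW|\le C_m\sup|W|$ for every $m$.
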